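\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sp}{\operatorname{Sp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Projections from compactly supported Gabor atoms]{Projections in noncommutative tori from compactly supported Gabor atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse of the density theorem of Gabor analysis for a prescribed atom. Let $d\ge2$ and let $g$ be an arbitrary nonzero smooth function with compact support in $\R^d$. Then the lattices over which $g$ generates a Gabor frame form an open and dense subset of the lattices of volume less than one in $\R^{2d}$. No analyticity is assumed, the support and the zeros of $g$ are unrestricted, and finitely many derivatives suffice. The same holds for band-limited atoms. Hence the construction that turns the Gaussian into Boca's projection works for each of these functions over a generic lattice, up to the critical volume.
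\end{abstract}
\maketitle

\section{Introduction}
Much of what is known about noncommutative tori comes from their projections. The noncommutative torus $\mathcal{A}_\Theta$ of a real skew-symmetric $2d\times 2d$ matrix $\Theta=(\theta_{jk})$ is the universal $C^*$-algebra with unitary generators subject to
\[
 U_jU_k=e^{2\pi i\theta_{jk}}U_kU_j .
\]
Rieffel obtained projections in these algebras from equivalence bimodules \cite{ri81,ri88}, and Boca carried out the construction for a Gaussian \cite{bo99}. Luef recognized in \cite{lu11} that the invertibility condition behind it is the frame property of a Gabor system.

For $z=(x,\omega)\in\R^{2d}$ put $\pi(z)g(t)=e^{2\pi i\omega\cdot t}g(t-x)$. Given an {\it atom} $g\in L^2(\R^d)$ and a lattice $\Lambda\subset\R^{2d}$, the system $\G(g,\Lambda)=\{\pi(\lambda)g:\lambda\in\Lambda\}$ is a {\it Gabor frame} when, for some $A,B>0$,
\[
 A\|f\|_2^2\le\sum_{\lambda\in\Lambda}|\langle f,\pi(\lambda)g\rangle|^2\le B\|f\|_2^2,\qquad f\in L^2(\R^d).
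\]
The {\it frame set} $\F(g)$ consists of all lattices with this property. By \cite{lu11} it is the range of existence of the projection attached to $g$. For a nonzero $g$ in Feichtinger's algebra, $\F(g)$ is open, contains all sufficiently fine lattices, and contains only lattices with $\vol(\Lambda)<1$, see \cite{feka04,grko19}. The basic question is how much of the region $\vol(\Lambda)<1$ it fills.

The main result of this paper, Theorem \ref{main}, gives the following answer. {\it If $d\ge2$, then $\F(g)$ is dense in the set of lattices of volume less than one for every nonzero $g\in C_c^\infty(\R^d)$.} For these atoms the density theorem is therefore the only obstruction that survives small perturbations of the lattice. In particular each of them generates lattice frames of redundancy arbitrarily close to one.

If the lattice is given and the atom may be adapted to it, the situation is well understood. Bekka settled the case of $L^2$ atoms \cite{be04}, and Jakobsen and Luef found Schwartz atoms for non-rational lattices \cite{jalu20}. The rational case was resolved by Enstad, Thiel and Vilalta \cite{enthvi25}, de Dios Pont, Liehr and Taylor \cite{dlt26}, and Caragea, Kolountzakis and Pfander \cite{ckp26}.

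Results for a prescribed atom mostly concern $d=1$. They cover the Gaussian \cite{ly92,sewa92} and, on rectangular lattices, totally positive functions \cite{dglst26} and the first Hermite function \cite{fape26}. Closest in spirit to our theorem is the work of Belov and Kulikov \cite{beku25}, who treat almost every function supported on an interval, on rectangular lattices of irrational volume. For $d\ge2$ attention has centered on the Gaussian \cite{grly20,luwa23,roulzl24}. Luef and Wang \cite{luwa23} obtain Gaussian frames over generic lattices whose volume is below a dimensional constant smaller than one. The only frames that we take from the literature are the Gaussian frames over product lattices, which also appear in the last section of \cite{lu11}.

Section 2 collects the facts that we use and introduces the Zibulski--Zeevi matrices of a rational lattice. In Section 3 we prove a criterion for a small shear of a rational lattice to carry a frame, verify it for compactly supported atoms, and deduce the main results. The last section discusses their scope.

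\section{Noncommutative tori and Gabor frames}
This section fixes the notation and states the known results on which the proof depends.

\subsection{Basics on noncommutative tori and modulation spaces}
The symplectic form on $\R^{2d}$ is $[(x,\omega),(y,\xi)]=y\cdot\omega-x\cdot\xi$. The operators $\rho(x,\omega)=e^{-\pi ix\cdot\omega}\pi(x,\omega)$ satisfy
\[
 \rho(z_1)\rho(z_2)=e^{\pi i[z_1,z_2]}\rho(z_1+z_2).
\]
If $\lambda_1,\dots,\lambda_{2d}$ is a basis of $\Lambda$, the operators $\pi(\lambda_j)$ generate $\mathcal{A}_\Theta$ with $\theta_{jk}=[\lambda_j,\lambda_k]$. We write $\mathcal{A}^1_s(\Lambda)$ for the algebra of sums $\sum_\lambda a(\lambda)\pi(\lambda)$ with $\sum_\lambda|a(\lambda)|(1+|\lambda|)^s<\infty$. The intersection of these algebras is the smooth noncommutative torus $\mathcal{A}^\infty(\Lambda)$. The space of lattices $\mathcal{L}=GL(2d,\R)/GL(2d,\Z)$ carries the quotient topology, and $\mathcal{L}_{<1}$ is the set of lattices with $\vol(\Lambda)<1$.

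Let $g_0(t)=e^{-\pi|t|^2}$. The {\it modulation space} $M^1_s=M^1_s(\R^d)$ is defined by the norm $\int|\langle h,\pi(z)g_0\rangle|(1+|z|)^s\,dz$. The space $M^1=M^1_0$ is Feichtinger's algebra, and $\bigcap_sM^1_s=\mathscr{S}(\R^d)$. We use the following standard properties, for which we refer to \cite{gr01,fo89}.

A function $h\in M^1$ is continuous, has integrable Fourier transform, and satisfies $\sum_{k\in\Z^d}\sup_{k+[0,1]^d}|h|\le C\|h\|_{M^1}$. If $h\in M^1_s$ with $s$ an integer, then $z\mapsto\pi(z)h$ is a $C^s$ map into $M^1$. If moreover $h$ has compact support, then $\xi\mapsto e^{2\pi i\xi\cdot t}h$ is an entire map from $\C^d$ into $M^1_s$.

For $S\in\Sp(2d,\R)$ the metaplectic operator $\mu(S)$ satisfies $\mu(S)\rho(z)\mu(S)^{-1}=\rho(Sz)$ and is bounded on $M^1_s$. Its phase plays no role below. With a suitable local choice of it, $S\mapsto\mu(S)h$ is continuous into $M^1$ for $h\in M^1$. We have
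\begin{equation}\label{cov}
 \F(\mu(S)h)=S\F(h).
\end{equation}

\begin{proposition}\label{known}
\hfill
\begin{enumerate}
\item[(a)] The pairs $(h,\Lambda)$ with $\Lambda\in\F(h)$ form an open subset of $M^1\times\mathcal{L}$, and they satisfy $\vol(\Lambda)<1$.
\item[(b)] Let $h\in M^1_s$ and $\Lambda\in\F(h)$, and let $S_{h,\Lambda}$ be the frame operator. Then $\G(h,\Lambda)$ spans a dense subspace of $M^1$, and $\tilde h=S_{h,\Lambda}^{-1/2}h$ lies in $M^1_s$. The element
${_\Lambda}\langle\tilde h,\tilde h\rangle=\sum_\lambda\langle\tilde h,\pi(\lambda)\tilde h\rangle\pi(\lambda)$
is a projection of trace $\vol(\Lambda)$ in $\mathcal{A}^1_s(\Lambda)$.
\item[(c)] We have $\alpha\Z^{2d}\in\F(g_0)$ for $0<\alpha<1$.
\item[(d)] Let $U,V$ be nonempty open subsets of the space of lattices of a fixed volume. Then $AU\cap V\ne\emptyset$ for all $A$ outside a compact subset of $SL(2d,\R)$.
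\end{enumerate}
\end{proposition}
Part (a) is due to Feichtinger and Kaiblinger \cite{feka04}. Part (b) rests on the Wiener lemma of Gr\"ochenig and Leinert \cite{grle04}, see \cite{gr07,lu11}. Part (c) follows from the theorem of Lyubarskii, Seip and Wallst\'en \cite{ly92,sewa92} by taking tensor products. Part (d) follows from the mixing theorem of Howe and Moore \cite{homo79}.

\subsection{Rational lattices and Zibulski--Zeevi matrices}
Let $\Lambda\subset\Q^{2d}$ be a lattice. Choose an even integer $N>0$ with $N\Z^{2d}\subset\Lambda\subset N^{-1}\Z^{2d}$, and put $\mathbb{G}=N^{-1}\Z^d$. For $h\in M^1$ and a bounded function $\psi$ on $\mathbb{G}$ we set
\begin{equation}\label{Phi}
 \Phi_h\psi(x,\omega)=\sum_{m\in\mathbb{G}}\psi(m)e^{2\pi i\omega\cdot m}h(m-x).
\end{equation}
On the finite-dimensional space of $N\Z^d$-periodic functions $c$ on $\mathbb{G}$ we define
\[
 D_h(z)c=\big(\Phi_hc(z+\lambda)\big)_{\lambda\in\Lambda\cap[0,N)^{2d}} .
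\]
This is a version of the matrix of Zibulski and Zeevi \cite{zize97}. It depends continuously on $(h,z)\in M^1\times\R^{2d}$, and
\begin{equation}\label{per}
 D_h(x+Nk,\omega+Nl)=e^{2\pi iNk\cdot\omega}D_h(x,\omega),\qquad k,l\in\Z^d .
\end{equation}
The equation $D_h(z)c=0$ says that the functional $\sum_mc(m)\delta_m$ on $M^1$ annihilates $\pi(z+\lambda)h$ for all $\lambda\in\Lambda$. By Proposition \ref{known}(b),
\begin{equation}\label{inj}
 \Lambda\in\F(h)\quad\Longrightarrow\quad D_h(z)\text{ is injective for every }z\in\R^{2d}.
\end{equation}

To change coordinates we need an invariant description of the points where injectivity fails. Let $\Gamma\subset\Lambda$ have finite index and satisfy $[\Gamma,\Gamma]\subset2\Z$. Let $\Sigma(h,\Lambda,\Gamma)$ be the set of $z\in\R^{2d}$ for which some nonzero $F\in(M^1)'$ satisfies
\begin{equation}\label{bloch}
 F\circ\rho(\gamma)=F\quad(\gamma\in\Gamma),\qquad F(\pi(z+\lambda)h)=0\quad(\lambda\in\Lambda).
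\end{equation}
The functionals fixed by $\rho(N\Z^{2d})$ are the periodic combs $\sum_mc(m)\delta_m$. Thus $\Sigma(h,\Lambda,N\Z^{2d})$ is the set where $D_h$ is not injective.

\begin{lemma}\label{change}
We have $\Sigma(\mu(S)h,S\Lambda,S\Gamma)=S\,\Sigma(h,\Lambda,\Gamma)$ for $S\in\Sp(2d,\Q)$. If $\Gamma_1\subset\Gamma$ has finite index, then $\Sigma(h,\Lambda,\Gamma_1)$ is covered by finitely many translates of $\Sigma(h,\Lambda,\Gamma)$.
\end{lemma}
\begin{proof}
For the first claim replace $F$ by $F\circ\mu(S)^{-1}$. Now let $z\in\Sigma(h,\Lambda,\Gamma_1)$. The finite abelian group $\Gamma/\Gamma_1$ acts on the solutions of \eqref{bloch} for $\Gamma_1$. Hence there is a solution $F\neq0$ with $F\circ\rho(\gamma)=\chi(\gamma)F$ for a character $\chi$ of this group. Choose $z_\chi$ with $e^{2\pi i[z_\chi,\gamma]}\chi(\gamma)=1$ on $\Gamma$. Then $F\circ\rho(z_\chi)$ is fixed by $\rho(\Gamma)$ and shows that $z-z_\chi\in\Sigma(h,\Lambda,\Gamma)$.
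\end{proof}

\section{Projections from compactly supported atoms}
From now on $d\ge2$ and $n=d-1$. We write $t=(t_1,t')$ with $t'=(t_2,\dots,t_d)$, and we put
\[
 \eta=(0,e_1)\in\R^{2d},\qquad H=\{(x,\omega)\in\R^{2d}:\omega_1=0\}.
\]
Points of $H$ are written as $(x_1,z')$ with $z'=(x',\omega')\in\R^{2n}$.

Let $\Lambda$ and $N$ be as in Section 2.2, and let $h\in M^1$ vanish outside a slab $|t_1|\le T$. Then only finitely many values of $m_1$ contribute to \eqref{Phi}. Hence $\Phi_h\psi$ is defined and continuous for every $\psi$ that is $N$-periodic in $m'$. Moreover, for $z\in H$ the matrix $D_h(z+\omega_1\eta)$ is a Laurent polynomial in
\[
 \zeta=e^{2\pi i\omega_1/N},
\]
so it is defined for complex $\omega_1$. We put
\[
 B(h)=\{z\in H: D_h(z+\omega_1\eta)\text{ is not injective for some }\omega_1\in\C\}.
\]

We begin with a criterion for the frame property. It does not require $B(h)$ to be empty. The proof combines exponential weights, in the manner of Combes and Thomas \cite{coth73}, with Beurling's method of weak limits, which was applied to Gabor frames in \cite{grorro15}.

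\begin{lemma}\label{shear}
Let $h\in M^1$ vanish outside a slab $|t_1|\le T$, and let $\ell=(1,\ell')\in H$. Suppose that for every $z\in H$
\begin{enumerate}
\item[(A)] $D_h(z+\omega_1\eta)$ is injective for some $\omega_1$;
\item[(B)] the set of $\tau$ with $z+\tau\ell\notin B(h)$ is dense in $\R$.
\end{enumerate}
Then $\Lambda_\eps=\{(a,b)+\eps a_1\ell:(a,b)\in\Lambda\}$ belongs to $\F(h)$ for all sufficiently small $\eps>0$.
\end{lemma}
\begin{proof}
Suppose that $\Lambda_\eps\notin\F(h)$ along a sequence $\eps\to0$. We pass to subsequences freely and write $\Phi=\Phi_h$. All functions on $\mathbb{G}$ in this proof are $N$-periodic in $m'$, and $\|\psi\|$ is the $\ell^2$ norm over one such period.

{\it Step 1: approximate solutions.} The group $K=(\{0\}\times N\Z^n)\times N\Z^d$ lies in $\Lambda_\eps$, and $|\Phi\psi|$ is $K$-periodic. For $f\in C_c(\R^d)$ and $z=(x,\omega)$ in $Q=H\cap[0,1/N]^{2d}$ put
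\[
 \psi_z(m)=\sum_{k\in\{0\}\times N\Z^n}f(m+k-x)e^{-2\pi i\omega\cdot(m+k)} .
\]
Parseval's identity gives $\|f\|_2^2=N^n\int_Q\|\psi_z\|^2dz$. Applied on each coset of $K$, first in the frequency variables and then in the time variables, it also gives
\[
 \sum_{\lambda\in\Lambda_\eps}\Big|\int f\cdot\pi(\lambda)h\Big|^2=\frac1N\int_Q\sum_{\lambda\in\Lambda_\eps/K}|\Phi\psi_z(z+\lambda)|^2\,dz .
\]
The upper frame bound holds because $h\in M^1$, so the lower one fails. Hence for every $\delta>0$ there are $z\in H$ and a square summable $\psi\ne0$ with
\[
 \sum_{\lambda\in\Lambda_\eps/K}|\Phi\psi(z+\lambda)|^2\le\delta^2\|\psi\|^2 .
\]

For $j\in\Z$ let $\alpha_j$ be the maximum of $|\psi(m)|$ over $Nj\le m_1<N(j+1)$. Let $\beta_j$ be the maximum of $|\Phi\psi|$ over the points of $z+\Lambda_\eps$ whose first coordinate is within $1/\eps$ of $Nj$. Then $\sum\beta_j^2\le C_\eps\delta^2\sum\alpha_j^2$, where $C_\eps$ denotes constants independent of $\delta$.

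Call $j$ a peak if $\alpha_k\le e^{\eps|k-j|}\alpha_j$ for all $k$. For given $k$, an index $j$ that maximizes $\alpha_je^{-\eps|k-j|}$ is a peak and satisfies $\alpha_k\le\alpha_je^{-\eps|k-j|}$. Therefore $\sum_k\alpha_k^2\le C_\eps\sum_{\text{peaks}}\alpha_j^2$, and some peak has $\beta_j\le C_\eps\delta\alpha_j$.

We take $\delta$ small, translate this peak to $j=0$ and normalize. This yields $z_\eps\in H$ and $\psi_\eps$ with
\begin{gather}
 \max_{0\le m_1<N}|\psi_\eps(m)|=1,\qquad |\psi_\eps(m)|\le e^2\quad\text{for }|m_1|\le1/\eps,\label{norm}\\
 |\Phi\psi_\eps(y)|\le e^{-1/\eps^2}\quad\text{for }y\in z_\eps+\Lambda_\eps\text{ with }|y_1|\le1/\eps.\label{res}
\end{gather}
The lattice $\Lambda_\eps$ contains $K\cap H$ and $N(e_1,0)+\eps N\ell$. We may thus choose $z_\eps$ bounded, and assume $z_\eps\to z_0\in H$.

{\it Step 2: the weight.} By (A), the matrix $D_h(z_0+\omega_1\eta)$ is injective for all but finitely many $\omega_1\in\C/N\Z$. Choose $p>0$ such that no exception has $\Im\omega_1=\pm p$. By compactness there is $0<r<1/2$ such that $D_h(z_0+\tau\ell+\omega_1\eta)$ is injective for $|\tau|\le r$ and $\Im\omega_1=\pm p$. By (B) and compactness there are $|\tau_1|<r/4$ and $0<r_1<r/4$ such that it is also injective for $|\tau-\tau_1|\le r_1$ and $|\Im\omega_1|\le p$.

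Let $\varphi$ be a smooth concave function with $\varphi(\tau)=-p|\tau-\tau_1|$ for $|\tau-\tau_1|\ge r_1$. Then $\varphi\le0$, $|\varphi'|\le p$ and $\varphi(0)\ge-pr/4>\varphi(\pm r)$. By construction,
\begin{equation}\label{ell}
 D_h(z_0+\tau\ell+\omega_1\eta)\text{ is injective if }|\tau|\le r\text{ and }\Im\omega_1=\varphi'(\tau).
\end{equation}

{\it Step 3: the limit.} Let $m^\eps$ maximize $|\psi_\eps(m)|\exp(2\pi\varphi(\eps m_1)/\eps)$ over $|\eps m_1|\le r$. By \eqref{norm} the maximum is at least $\exp(2\pi\varphi(0)/\eps-2\pi pN)$. It follows that
\[
 |\psi_\eps(m^\eps)|\ge e^{-C/\eps},\qquad \varphi(\eps m_1^\eps)\ge\varphi(0)-C\eps .
\]
We may therefore assume $\eps m_1^\eps\to\tau_*$ with $|\tau_*|<r$. Choose $j_\eps\in N\Z$ with $0\le m_1^\eps-j_\eps<N$, and put $\chi_\eps(m)=\psi_\eps(m+j_\eps e_1)/|\psi_\eps(m^\eps)|$. For fixed $m$ and small $\eps$, maximality gives
\[
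 |\chi_\eps(m)|\le\exp\Big(\frac{2\pi}{\eps}\big(\varphi(\eps m_1^\eps)-\varphi(\eps m_1+\eps j_\eps)\big)\Big).
\]
Also $|\chi_\eps|$ takes the value $1$ on $0\le m_1<N$. So a subsequence converges pointwise to some $\chi\ne0$ with
\begin{equation}\label{growth}
 |\chi(m)|\le Ce^{-2\pi\varphi'(\tau_*)m_1}.
\end{equation}

Let $\lambda=(a,b)\in\Lambda$ and $y_\eps=z_\eps+\lambda+\eps(j_\eps+a_1)\ell$. For small $\eps$ the estimate \eqref{res} applies at the point $y_\eps+j_\eps(e_1,0)$. Hence $|\Phi\chi_\eps(y_\eps)|\le e^{C/\eps-1/\eps^2}$. With $z_*=z_0+\tau_*\ell$ we obtain
\begin{equation}\label{limit}
 \Phi\chi(z_*+\lambda)=0,\qquad\lambda\in\Lambda .
\end{equation}

Group $m_1$ and $a_1$ into blocks of length $N$. Then \eqref{limit} is a convolution equation on $\Z$ with a finitely supported matrix kernel. For periodic $c$ we have $\Phi(e^{2\pi i\omega_1m_1}c)(y)=\Phi c(y+\omega_1\eta)$. Hence the symbol of this kernel is injective at $e^{2\pi iN\omega_1}$ exactly when $D_h(z_*+\omega_1\eta)$ is injective. By \eqref{ell} the symbol has a smooth left inverse on the circle $\Im\omega_1=\varphi'(\tau_*)$. The Fourier coefficients of the left inverse are summable, so they give a left inverse of the convolution on sequences satisfying \eqref{growth}. Thus $\chi=0$, a contradiction.
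\end{proof}

Condition (B) asks for a direction in which $B(h)$ contains no segment. Because Kakeya sets exist, it is not enough that $B(h)$ has measure zero. The next lemma is a form of the familiar fact that Kakeya sets cannot be smooth. By a {\it $C^s$ hypersurface} we mean a set $\{F=0,\ \nabla F\ne0\}$ with a real function $F\in C^s(\R^{2n})$.

\begin{lemma}\label{kakeya}
Let $\tau_0,\dots,\tau_{2n}$ be distinct real numbers and let $Y_0,\dots,Y_{2n}$ be $C^{2n-1}$ hypersurfaces in $\R^{2n}$. Then the set of $b\in\R^{2n}$ for which there is $a\in\R^{2n}$ with $a+\tau_jb\in Y_j$ for all $j$ has measure zero.
\end{lemma}
\begin{proof}
Let $F_j$ define $Y_j$. For $J\subset\{0,\dots,2n\}$ let $Z_J$ be the set of $(a,b)$ at which the functions $F_j(a+\tau_jb)$, $j\in J$, vanish and have independent differentials. This is a $C^{2n-1}$ manifold of dimension $4n-|J|$. If $|J|\ge2$, then $2n-1>\dim Z_J-2n$. By Sard's theorem \cite{sa42} the critical values of the projection $(a,b)\mapsto b$ on $Z_J$ then form a null set.

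Suppose that $a+\tau_jb\in Y_j$ for all $j$. The $2n+1$ nonzero vectors $\nu_j=\nabla F_j(a+\tau_jb)$ are linearly dependent. Let $J$ index a minimal dependent subfamily. Then $|J|\ge2$, the relation $\sum_Jc_j\nu_j=0$ is unique up to a factor, and all $c_j$ are nonzero. Since the $\tau_j$ are distinct, $\nu=\sum_Jc_j\tau_j\nu_j\ne0$. Hence the differentials $(\nu_j,\tau_j\nu_j)$, $j\in J$, are independent, and $(a,b)\in Z_J$. Their combination $(0,\nu)$ annihilates the tangent space of $Z_J$. Thus $b$ is a critical value.
\end{proof}

We now fix $s=2d-3=2n-1$ and a nonzero compactly supported $g\in M^1_s$. Time-frequency shifts of $g$ do not change $\F(g)$, so we may assume that
\[
 \gamma(t_1)=2^{n/2}\int_{\R^n}g(t_1,u)e^{-\pi|u|^2}du\qquad\text{satisfies}\qquad\gamma(0)\ne0 .
\]
We embed $g$ in a holomorphic family that contains nearly Gaussian atoms. Let $\D$ be the open unit disc and $\T$ its boundary. For $|w|\le1$ let $W_w$ be the operator in the variables $t'$ that multiplies the Hermite functions of total degree $k$ by $w^k$. For $w=e^{i\vartheta}$ it is the metaplectic operator of a rotation through $\vartheta$ in each plane $(x_j,\omega_j)$, $j\ge2$. For $w\in\D$, Mehler's formula \cite{fo89} reads
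\begin{equation}\label{mehler}
 W_wg(t)=e^{-\pi t'\cdot t'}E(t_1,wt',w),
\end{equation}
where, for $y\in\C^n$,
\[
 E(t_1,y,w)=\Big(\frac{2}{1-w^2}\Big)^{n/2}\int_{\R^n}\exp\Big(-\pi\,\frac{2y\cdot y-4y\cdot u+(1+w^2)|u|^2}{1-w^2}\Big)g(t_1,u)\,du .
\]
Note that $E(t_1,0,0)=\gamma(t_1)$ and that $|E(t_1,y,w)|\le Ce^{C|y|^2}$ for $|w|\le1/2$. The map $w\mapsto W_wg$ is the Poisson integral of its boundary values. Hence it is continuous from $\overline{\D}$ into $M^1$ and holomorphic in $\D$.

For $\sigma\in\C$, $v\in\R$ and $|w|\le1$ we define
\[
 g_{\sigma,v,w}(t)=e^{2\pi i(\sigma t_1^2+vt_1t_2)}\,W_wg(t).
\]
All these atoms lie in $M^1$ and vanish outside one slab $|t_1|\le T$. For $(\sigma,w)\in\R\times\T$ we have
\[
 g_{\sigma,v,w}=\mu(S_{\sigma,v,w})g,\qquad S_{\sigma,v,w}\,\eta=\eta,
\]
with symplectic matrices that depend continuously on the parameters and satisfy $S_{0,0,1}=I$.

Fix $v$ and a real point $z$. As functions of $(\sigma,w)$, the entries of $D_{g_{\sigma,v,w}}(z)$ and their Laurent coefficients in $\zeta$ are continuous on $\C\times\overline{\D}$ and holomorphic on $\C\times\D$. We shall use the following uniqueness principle.
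\begin{enumerate}
\item[(U)] If a function with these two properties is not identically zero, then its zeros in $\R\times\T$ form a nowhere dense set.
\end{enumerate}
Indeed, suppose that it vanishes on the product of an interval and an arc. It is entire in $\sigma$, so it vanishes on the arc for all $\sigma$. A function in the disc algebra that vanishes on an arc is zero.

\begin{lemma}\label{seed}
Every nonempty open set $U\subset\mathcal{L}_{<1}$ meets $\F(g_{\sigma_*,0,0})$ for some $\sigma_*\in\C$.
\end{lemma}
\begin{proof}
Take $\sigma_*=i\kappa^2/2$ with $\kappa>0$, so that $g_{\sigma_*,0,0}(t)=\gamma(t_1)e^{-\pi\kappa^2t_1^2-\pi|t'|^2}$. Let $A_\kappa$ multiply $x_1$ by $\kappa$ and $\omega_1$ by $1/\kappa$. Then $\mu(A_\kappa)g_{\sigma_*,0,0}$ is a multiple of
\[
 \gamma(t_1/\kappa)g_0(t)=\int_\R\hat\gamma(\xi)\,e^{2\pi i\xi t_1/\kappa}g_0(t)\,d\xi .
\]
Since $\hat\gamma\in L^1$, this tends to $\gamma(0)g_0$ in $M^1$ as $\kappa\to\infty$. Choose $\alpha<1$ such that $U$ contains a lattice of volume $\alpha^{2d}$. By Proposition \ref{known}(a),(c) and \eqref{cov}, a fixed neighborhood $V$ of $\alpha\Z^{2d}$ lies in $A_\kappa\F(g_{\sigma_*,0,0})$ for all large $\kappa$. By Proposition \ref{known}(d), $A_\kappa U$ meets $V$ for large $\kappa$.
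\end{proof}

Next we arrange condition (A). It has to hold at every point of $H$, and we achieve this by making the lines parallel to $\eta$ almost dense in a torus.

\begin{lemma}\label{lines}
Let $U_1\subset\F(g_{\sigma_*,0,0})$ be nonempty and open. Then there are a lattice $\Lambda\in U_1$ contained in $\Q^{2d}$, an integer $N$ as in Section 2.2 and a neighborhood $\mathcal{N}$ of $I$ in $\Sp(2d,\R)$ with the following property. If $S\in\mathcal{N}$ and $S\eta=\eta$, then $S^{-1}\Lambda\in U_1$ and $h=\mu(S)g$ satisfies {\rm(A)}.
\end{lemma}
\begin{proof}
Pick $\Lambda_0\in U_1$ contained in $\Q^{2d}$ and a corresponding integer $N_0$. Put $\Gamma_0=N_0\Z^{2d}$, and write $D^0$ for the matrices of $\Lambda_0$. By \eqref{inj}, some maximal minor of $D^0_{g_{\sigma,0,w}}(0)$ is nonzero at $(\sigma_*,0)$. By (U) it is nonzero at points of $\R\times\T$ arbitrarily close to $(0,1)$. By continuity there are a nonempty open set $\mathcal{O}\subset\Sp(2d,\R)$ and an open ball $V\subset\R^{2d}$ such that
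\[
 S^{-1}\Lambda_0\in U_1,\qquad\Sigma(\mu(S)g,\Lambda_0,\Gamma_0)\cap(V+\Gamma_0)=\emptyset\qquad\text{for }S\in\mathcal{O}.
\]

Consider the vectors $e$ such that every line parallel to $e$ meets $V+\Gamma_0$. They form an open set, because $\R^{2d}/\Gamma_0$ is compact, and this set is dense by Kronecker's theorem. The map $S\mapsto S\eta$ is open, and $\Sp(2d,\Q)$ is dense in $\Sp(2d,\R)$. Hence $e=S_0\eta$ is such a vector for some rational $S_0\in\mathcal{O}$. Put $\Lambda=S_0^{-1}\Lambda_0$ and $\mathcal{N}=S_0^{-1}\mathcal{O}$, and choose $N$ so that in addition $N\Z^{2d}\subset S_0^{-1}\Gamma_0$.

Let $S\in\mathcal{N}$ fix $\eta$. Up to a unimodular factor,
\[
 \pi(z+\tau e+\lambda)\mu(S_0S)g=\pi(z+\lambda)\mu(S_0S)(e^{2\pi i\tau t_1}g),
\]
and the right side is entire in $\tau$. On each line $z+\R e$, the set $\Sigma(\mu(S_0S)g,\Lambda_0,\Gamma_0)$ is thus the common zero set of entire functions. It is not the whole line, so it is discrete. By Lemma \ref{change}, the set $\Sigma(\mu(S)g,\Lambda,N\Z^{2d})$ meets every line parallel to $\eta$ in a countable set. This implies (A).
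\end{proof}

The following lemma is the central step. It shows that the maximal minors have no common factor as polynomials in $\zeta$, whatever the support of $g$ looks like. The argument is modelled on Cousin's observation \cite{co10} that irrational periods can force all Fourier coefficients of a holomorphic function to vanish.

\begin{lemma}\label{coprime}
Let $v$ be irrational, let $\Lambda\subset\Q^{2d}$ belong to $\F(g_{\sigma_*,v,0})$, and fix $x_1\in\R$. Then there is a polynomial $R=R(z',\sigma,w)$ in the Laurent coefficients of the entries of $D_{g_{\sigma,v,w}}((x_1,z')+\omega_1\eta)$ with two properties. It does not vanish identically on $\R^{2n}\times\C\times\D$, and for $|w|\le1$ it vanishes whenever $(x_1,z')\in B(g_{\sigma,v,w})$.
\end{lemma}
\begin{proof}
Write $D$ for this matrix. For $w\in\D$, formula \eqref{mehler} shows that $W_wg$ is entire in $t'$. It has Gaussian decay in $\Re t'$, locally uniformly in $\Im t'$ and $w$. Hence the Laurent coefficients of $D$ extend holomorphically to
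\[
 \mathcal{X}=\{(z',\sigma,w)\in\C^{2n}\times\C\times\D\}.
\]

{\it Step 1: a circle without zeros.} We claim that there is $0<\delta<1/2$ such that $D$ is injective whenever $\Im\omega_1=v\Im x_2$ and $(z',\sigma,w)$ lies in the connected open set
\[
 \Omega=\{|\sigma-\sigma_*|<\delta,\ |w|<\delta,\ |w|\,|\Im z'|<\delta\}.
\]
Let $\alpha=\Im x'$ and $\beta=\Im\omega'$, with coordinates indexed by $2,\dots,d$. The vectors
\[
 X=(x_1,\ \Re x'-\beta),\qquad Y=(\omega_1-v(\beta_2+i\alpha_2),\ \Re\omega'+\alpha)
\]
are real. Completing the square in \eqref{mehler} gives
\[
 e^{2\pi i\omega\cdot t}g_{\sigma,v,w}(t-x)=C_0\,e^{2\pi iY\cdot t}k(t-X),\qquad t\in\R^d,
\]
where $C_0\ne0$ does not depend on $t$ and
\[
 k(t)=e^{2\pi i(\sigma t_1^2+vt_1t_2)}e^{-\pi|t'|^2}E\big(t_1,\,wt'-w(\beta+i\alpha),\,w\big).
\]
Thus $D$ arises from $D_k(X,Y)$ by multiplying the rows by nonzero numbers.

By the continuity and the growth bound of $E$, the quantity $\sup_te^{|t|^2}|k(t)-g_{\sigma_*,v,0}(t)|$ tends to zero with $\delta$, uniformly on $\Omega$. So $D_k$ is uniformly close to $D_{g_{\sigma_*,v,0}}$ on $\R^{2d}$. The latter matrix is uniformly bounded below, by \eqref{per} and \eqref{inj}. This proves the claim.

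{\it Step 2: the minors are coprime.} Regard the maximal minors $\Delta_j$ of $D$ as Laurent polynomials in $\zeta$ over the field of meromorphic functions on $\mathcal{X}$. By Step 1 they are not all zero. Let $P$ be their greatest common divisor, normalized to be a monic polynomial with $P(0)\ne0$. Translating $z'$ by an element of $N\Z^{2n}$ multiplies all minors by a factor independent of $\zeta$, by \eqref{per}. Hence the coefficients of $P$ are $N\Z^{2n}$-periodic in $z'$.

Suppose that $\deg P\ge1$. Let $Z\subset\mathcal{X}$ be the proper analytic set formed by the poles of the coefficients and the zeros of $P(0)$. Off $Z$, every root of $P$ is a common zero of the minors. By Step 1, at points of $\Omega\setminus Z$ no root lies on the circle
\[
 |\zeta|=e^{-2\pi v\Im x_2/N}.
\]
As $\Omega\setminus Z$ is connected, the number of roots inside this circle is constant. If it is positive, let $\Pi$ be the product of these roots. Otherwise let $\Pi=1/P(0)$. In both cases $\Pi$ is holomorphic, periodic and without zeros on $\Omega\setminus Z$, and
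\[
 |\Pi|\le e^{-2\pi\nu\Im x_2},
\]
where $\nu$ is a nonzero integer multiple of $v/N$. By Riemann's extension theorem $\Pi$ extends to $\Omega$ with the same bound.

For $\xi\in N^{-1}\Z^{2n}$ consider the Fourier coefficient
\[
 \Pi_\xi(\sigma,w)=N^{-2n}\int_{[0,N]^{2n}}\Pi(z',\sigma,w)e^{-2\pi i\xi\cdot z'}dz' .
\]
It is holomorphic for $|\sigma-\sigma_*|<\delta$ and $|w|<\delta$. Let $\xi_0\in\R^{2n}$ have $x_2$-coordinate $\nu$ and all other coordinates zero. Since $\nu$ is irrational, $\xi\ne\xi_0$. Shifting the contour by $iy$ with $|y|<\delta/|w|$ gives $|\Pi_\xi|\le e^{2\pi(\xi-\xi_0)\cdot y}$. Optimizing in $y$, we find
\[
 |\Pi_\xi(\sigma,w)|\le\exp\big(-2\pi\delta|\xi-\xi_0|/|w|\big).
\]
So $\Pi_\xi$ vanishes to infinite order at $w=0$, and hence identically. This holds for every $\xi$, so $\Pi=0$, a contradiction. Thus $P=1$.

{\it Step 3: conclusion.} Let $\mathcal{R}$ be the $\C$-algebra of functions on $\mathcal{X}$ generated by the Laurent coefficients. It is an integral domain. Greatest common divisors do not change under field extension, so the minors are coprime over its field of fractions. Clearing denominators in B\'ezout's identity gives $\sum_jA_j\Delta_j=R$ with $A_j\in\mathcal{R}[\zeta,\zeta^{-1}]$ and $0\ne R\in\mathcal{R}$. For real $z'$ this identity extends by continuity to $|w|=1$, and it shows that $R$ vanishes wherever the minors have a common zero. Finally, a holomorphic function on $\mathcal{X}$ that vanishes for all real $z'$ is zero.
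\end{proof}

\begin{lemma}\label{slices}
Let $v$ and $\Lambda$ be as in Lemma \ref{coprime}. For a dense set of $(\sigma,w)\in\R\times\T$, each of the slices
\[
 B_{x_1}=\{z'\in\R^{2n}:(x_1,z')\in B(g_{\sigma,v,w})\},\qquad x_1\in\Q,
\]
is covered by countably many $C^s$ hypersurfaces.
\end{lemma}
\begin{proof}
Let $R_{x_1}$ be given by Lemma \ref{coprime}. By (U), the pairs $(\sigma,w)\in\R\times\T$ for which $R_{x_1}(\cdot,\sigma,w)$ vanishes on all of $\R^{2n}$ form a nowhere dense set.

Fix $u\in\R^n$ with rationally independent coordinates. The rotation belonging to $w=e^{i\vartheta}$ takes $(0,u)\in\R^{2n}$ to $e=(\pm u\sin\vartheta,\,u\cos\vartheta)$. The coordinates of $e$ are rationally independent for all but countably many $\vartheta$. By Baire's theorem there is a dense set of $(\sigma,w)$ for which this independence holds and $R_{x_1}(\cdot,\sigma,w)\not\equiv0$ for all $x_1\in\Q$. Fix such a pair and $x_1\in\Q$, and write $S=S_{\sigma,v,w}$ and $R=R_{x_1}(\cdot,\sigma,w)$.

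Let $\mathcal{C}$ be the algebra of functions on $\R^{2n}$ that are real analytic on every line parallel to $e$ and whose derivatives $\partial_e^j$, $j\ge0$, are all of class $C^s$. We claim that $R\in\mathcal{C}$. View $e$ as a vector in $\R^{2d}$ with $x_1=\omega_1=0$. On vectors with $x_1=0$, the symplectic matrix of the factor $e^{2\pi i(\sigma t_1^2+vt_1t_2)}$ only adds a multiple of $\eta$. Since $S\eta=\eta$, we have $e=S(0,\xi)$ for some $\xi\in\R^d$. Consequently
\[
 \pi(z+\tau e)\mu(S)g=e^{iq(z,\tau)}\,\pi(z)\mu(S)(e^{2\pi i\tau\xi\cdot t}g)
\]
with a real polynomial $q$. The map $\tau\mapsto e^{2\pi i\tau\xi\cdot t}g$ is entire into $M^1_s$. Hence, for fixed $x_1$ and real $\omega_1$, the entries of $D_{\mu(S)g}$ lie in $\mathcal{C}$. Their Laurent coefficients are linear combinations of their values at finitely many real $\omega_1$. This proves the claim.

Let $z'\in B_{x_1}$. By Kronecker's theorem the line $z'+\R e$ is dense modulo $N\Z^{2n}$. So there is $k\in N\Z^{2n}$ such that the real or the imaginary part $F$ of $R(\cdot+k)$ is not identically zero on this line. Since $B_{x_1}$ is periodic, $F(z')=0$. Let $j\ge1$ be the order of this zero along the line. Then $z'$ lies on the $C^s$ hypersurface defined by $\partial_e^{j-1}F$. Only countably many functions occur in this way.
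\end{proof}

We are ready to prove the main result.

\begin{theorem}\label{main}
Let $d\ge2$, and let $g\in M^1_{2d-3}(\R^d)$ be nonzero. Suppose that $g$ or $\hat g$ has compact support. Then $\F(g)$ is an open and dense subset of $\mathcal{L}_{<1}$.
\end{theorem}
\begin{proof}
By Proposition \ref{known}(a), $\F(g)$ is an open subset of $\mathcal{L}_{<1}$. The Fourier transform is metaplectic, so by \eqref{cov} we may assume that $g$ has compact support and is normalized as above.

Let $U\subset\mathcal{L}_{<1}$ be nonempty and open. By Lemma \ref{seed}, the open set $U_1=U\cap\F(g_{\sigma_*,0,0})$ is nonempty for some $\sigma_*$. Let $\Lambda$, $N$ and $\mathcal{N}$ be given by Lemma \ref{lines}. By Proposition \ref{known}(a) we can choose an irrational $v$ so small that $\Lambda\in\F(g_{\sigma_*,v,0})$ and $S_{0,v,1}\in\mathcal{N}$. Then choose $(\sigma,w)$ as in Lemma \ref{slices} with $S=S_{\sigma,v,w}\in\mathcal{N}$. We have $S^{-1}\Lambda\in U$, and $h=\mu(S)g$ satisfies (A).

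Apply Lemma \ref{kakeya} to every choice of $2n+1$ distinct rational numbers $\tau_j$ and of hypersurfaces $Y_j$ from the countable covers of the slices $B_{\tau_j}$. Choose $\ell'\in\R^{2n}$ outside the resulting countably many null sets. Then a line in $H$ parallel to $\ell=(1,\ell')$ contains at most $2n$ points of $B(h)$ with rational first coordinate. So (B) holds.

By Lemma \ref{shear} and \eqref{cov}, we have $S^{-1}\Lambda_\eps\in\F(g)$ for small $\eps>0$. These lattices converge to $S^{-1}\Lambda\in U$. Hence $\F(g)$ meets $U$.
\end{proof}

The theorem applies to every nonzero $g\in C_c^{3d-2}(\R^d)$. Indeed, such a function has compact support and $(1+|\omega|)^{2d-3}\hat g\in L^1$, so it lies in $M^1_{2d-3}$. For noncommutative tori we obtain the following consequence.

\begin{theorem}\label{proj}
Let $d\ge2$, and let $g\ne0$ be such that $g$ or $\hat g$ lies in $C_c^\infty(\R^d)$. For all $\Lambda$ in an open and dense subset of $\mathcal{L}_{<1}$, the operator $S_{g,\Lambda}$ is invertible and $\tilde g=S_{g,\Lambda}^{-1/2}g$ is a Schwartz function. For these lattices ${_\Lambda}\langle\tilde g,\tilde g\rangle$ is a projection of trace $\vol(\Lambda)$ in $\mathcal{A}^\infty(\Lambda)$. If $\vol(\Lambda)\ge1$, then $S_{g,\Lambda}$ is not invertible.
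\end{theorem}
\begin{proof}
The operator $S_{g,\Lambda}$ is invertible exactly when $\Lambda\in\F(g)$. Apply Theorem \ref{main}, and then Proposition \ref{known}(b) for every $s$.
\end{proof}

In \cite{lu11} the higher-dimensional examples are Gaussians over product lattices, which form a nowhere dense family. Theorem \ref{proj} reaches the same critical volume for all smooth compactly supported atoms and for generic lattices. By Baire's theorem, one residual subset of $\mathcal{L}_{<1}$ serves any given countable family of such atoms.

\section{Final remarks}
The duality principle, see \cite{grko19}, states that $\G(g,\Lambda)$ is a frame exactly when the Gabor system over the adjoint lattice $\Lambda^\circ=\{z:[z,\Lambda]\subset\Z\}$ is a Riesz sequence. The map $\Lambda\mapsto\Lambda^\circ$ is a homeomorphism of $\mathcal{L}$ that inverts volumes. Theorem \ref{main} is therefore equivalent to the following statement.

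\begin{theorem}
Let $g$ be as in Theorem \ref{main}. Then $\G(g,\Lambda)$ is a Riesz sequence for an open and dense set of lattices of volume greater than one.
\end{theorem}

Exceptional lattices cannot be avoided. If $g$ has compact support and $a$ is large, the Gabor system over $(a\Z\times\Z^{d-1})\times b\Z^d$ is incomplete for every $b>0$. This gives exceptions of every volume. There are also rational lattices in $\mathcal{L}_{<1}$ that admit no frame with an atom in $M^1$ \cite{dlt26,ckp26}.

Three questions are not answered here. First, we do not show that $\mathcal{L}_{<1}\setminus\F(g)$ has measure zero, and the proof gives no estimate of the frame bounds. Second, the proof does not cover $d=1$, because Lemma \ref{coprime} needs the cross term $vt_1t_2$. Third, we do not know whether Theorem \ref{main} holds for every nonzero Schwartz function.

\begin{thebibliography}{99}
\bibitem{be04} B. Bekka, Square integrable representations, von Neumann algebras and an application to Gabor analysis, J. Fourier Anal. Appl. 10 (2004).
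\bibitem{beku25} Yu. Belov and A. Kulikov, Frames for compactly supported functions with irrational density, arXiv:2512.04594.
\bibitem{bo99} F. Boca, Projections in rotation algebras and theta functions, Comm. Math. Phys. 202 (1999).
\bibitem{ckp26} A. Caragea, M. N. Kolountzakis and G. E. Pfander, Tilings, packings, and the existence of Schwartz-class Gabor windows, arXiv:2608.06679.
\bibitem{coth73} J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34 (1973).
\bibitem{co10} P. Cousin, Sur les fonctions triplement p\'eriodiques de deux variables, Acta Math. 33 (1910).
\bibitem{dglst26} J. de Dios Pont, K. Gr\"ochenig, L. Liehr, I. Shafkulovska and M. A. Taylor, Gabor frames of totally positive functions: a complete characterization, arXiv:2608.04992.
\bibitem{dlt26} J. de Dios Pont, L. Liehr and M. A. Taylor, On the existence problem of regular Gabor frames, arXiv:2606.26052.
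\bibitem{enthvi25} U. Enstad, H. Thiel and E. Vilalta, Criteria for the existence of Schwartz Gabor frames over rational lattices, Int. Math. Res. Not. (2025).
\bibitem{fape26} M. Faulhuber and P. Petersen, The frame set of the first Hermite function, arXiv:2609.02610.
\bibitem{feka04} H. G. Feichtinger and N. Kaiblinger, Varying the time-frequency lattice of Gabor frames, Trans. Amer. Math. Soc. 356 (2004).
\bibitem{fo89} G. B. Folland, {\it Harmonic Analysis in Phase Space}, Princeton University Press, 1989.
\bibitem{gr01} K. Gr\"ochenig, {\it Foundations of Time-Frequency Analysis}, Birkh\"auser, 2001.
\bibitem{gr07} K. Gr\"ochenig, Gabor frames without inequalities, Int. Math. Res. Not. (2007).
\bibitem{grko19} K. Gr\"ochenig and S. Koppensteiner, Gabor frames: characterizations and coarse structure, arXiv:1803.05271.
\bibitem{grle04} K. Gr\"ochenig and M. Leinert, Wiener's lemma for twisted convolution and Gabor frames, J. Amer. Math. Soc. 17 (2004).
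\bibitem{grly20} K. Gr\"ochenig and Yu. Lyubarskii, Sampling of entire functions of several complex variables on a lattice and multivariate Gabor frames, Complex Var. Elliptic Equ. 65 (2020).
\bibitem{grorro15} K. Gr\"ochenig, J. Ortega-Cerd\`a and J. L. Romero, Deformation of Gabor systems, Adv. Math. 277 (2015).
\bibitem{homo79} R. Howe and C. C. Moore, Asymptotic properties of unitary representations, J. Funct. Anal. 32 (1979).
\bibitem{jalu20} M. S. Jakobsen and F. Luef, Duality of Gabor frames and Heisenberg modules, J. Noncommut. Geom. 14 (2020).
\bibitem{lu11} F. Luef, Projections in noncommutative tori and Gabor frames, Proc. Amer. Math. Soc. 139 (2011).
\bibitem{luwa23} F. Luef and X. Wang, Gaussian Gabor frames, Seshadri constants and generalized Buser--Sarnak invariants, Geom. Funct. Anal. 33 (2023).
\bibitem{ly92} Yu. Lyubarskii, Frames in the Bargmann space of entire functions, Adv. Soviet Math. 11 (1992).
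\bibitem{ri81} M. A. Rieffel, $C^*$-algebras associated with irrational rotations, Pacific J. Math. 93 (1981).
\bibitem{ri88} M. A. Rieffel, Projective modules over higher-dimensional noncommutative tori, Canad. J. Math. 40 (1988).
\bibitem{roulzl24} J. L. Romero, A. Ulanovskii and I. Zlotnikov, Sampling in the shift-invariant space generated by the bivariate Gaussian function, J. Funct. Anal. 287 (2024).
\bibitem{sa42} A. Sard, The measure of the critical values of differentiable maps, Bull. Amer. Math. Soc. 48 (1942).
\bibitem{sewa92} K. Seip and R. Wallst\'en, Density theorems for sampling and interpolation in the Bargmann--Fock space II, J. Reine Angew. Math. 429 (1992).
\bibitem{zize97} M. Zibulski and Y. Y. Zeevi, Analysis of multiwindow Gabor-type schemes by frame methods, Appl. Comput. Harmon. Anal. 4 (1997).
\end{thebibliography}
\end{document}
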